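\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\bpf}[1][Proof]{{\noindent {\sc #1: }}}
\newcommand{\epf}{{{\hfill $\Box$ \smallskip}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\title[Random switching at deterministic times]{Finitely many ergodic measures for almost every random switching at deterministic times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Markov chain that applies, at each unit of time, one of finitely many smooth diffeomorphisms of a closed manifold, chosen at random. For almost every choice of two or more diffeomorphisms, in the sense of prevalence, we prove that the chain has finitely many ergodic invariant measures, that time averages converge to one of them from every initial point, and that the law of the chain converges exponentially fast, up to a finite period. The dimension is arbitrary, and neither hyperbolicity nor preservation of volume is assumed. Thus one coin toss per step suffices for the random analogue of the finiteness conjecture of Palis. The results extend to a class of switched flows whose holding times take finitely many values, and fast switching gives $C^k$ invariant densities. The proof integrates by parts in the maps themselves, in place of the switching times.
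\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that the basic ergodic theory of random switching remains valid, for almost every system, when the switching times have no density at all. We allow switches only at multiples of a fixed time step, so that the randomness may be reduced to a sequence of coin tosses.

For switching between vector fields at exponential times, the theory is well developed. A H\"ormander condition at an accessible point implies that the invariant measure is unique and absolutely continuous \cite{BH12,BLMZ15}. Without accessibility, H\"ormander conditions still give finitely many ergodic measures \cite{BT23}. Bakhtin, Hurth, Lawley and Mattingly \cite{BHLM18} proved smoothness of invariant densities for a class of flows on $\T^2$, and Bena\"im and Tough \cite{BT22,BT23} obtained $C^k$ densities under fast switching. All these arguments draw their regularity from the density of the holding times. As observed in \cite{BHLM18}, the exponential law may be replaced by other laws with smooth densities. When the holding times take finitely many values, however, every transition probability is finitely supported. There is then no strong Feller property, and there is no time variable in which to integrate by parts.

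The same obstacle appears in smooth dynamics. Palis \cite{Pal00} conjectured that a dense set of diffeomorphisms have finitely many physical measures that describe almost every orbit. Some restriction is needed, since infinitely many sinks coexist for locally generic maps and families \cite{New79,Ber16}. Ara\'ujo \cite{Ara00} proved finiteness in the presence of absolutely continuous noise. For finitely many maps applied at random, finiteness is known on the circle in the absence of finite orbits \cite{Mal17}, and under contraction on average \cite{BM24}. Under hypotheses of hyperbolicity or expansion on average there are deep results on classification, ergodicity, mixing and equidistribution, which are most complete for systems that preserve volume or nearly do so \cite{BRH17,DD25,DDZ26,BZ26,BEFR26}. DeWitt and Dolgopyat \cite[Section 1.2.3]{DD25} raise the problem of describing generic random systems in connection with the conjecture of Palis. We know of no earlier finiteness theorem for a dense set of pairs of diffeomorphisms in dimension two or higher when volume need not be preserved.

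Our main result, Theorem~\ref{thm:main}, provides such a theorem in every dimension. For almost every pair, or longer tuple, of $C^\infty$ diffeomorphisms there are finitely many ergodic invariant measures. They govern every initial point, and convergence is exponential. In particular, an accessible point implies uniqueness, just as for exponential switching. The theorem also covers a class of autonomous flows that includes conjugates of linear flows on the torus, the basic examples of \cite{BHLM18}. As a by-product we obtain $C^k$ densities under fast switching (Theorem~\ref{thm:smooth}). For specially constructed M\"obius maps, smooth densities arising from finitely supported noise go back to Bourgain \cite{Bou12}. Our set of systems has full measure and is dense. We do not prove that it contains an open set, and we say nothing about a single diffeomorphism.

The proof regards the fine structure of a typical diffeomorphism as noise that has been sampled once and frozen. A trajectory that visits a small ball only once cannot distinguish frozen noise from fresh noise, and fresh noise can be integrated by parts. This leads to an estimate of the asymptotic strong Feller type introduced by Hairer and Mattingly \cite{HM06}. Several other ideas are borrowed. Expanding into products of centered operators, and excluding short pairs of cycles, are techniques from the theory of random regular graphs, see \cite{Bor20}. Our estimate on nearly periodic points is in the spirit of Kaloshin and Hunt \cite{KH07}, and its proof uses the foldings of Stallings \cite{Sta83}. Operator renewal equations are used as in \cite{Sar02}.

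The paper is arranged as follows. Section~\ref{sec:system} defines the systems and states the results, and Section~\ref{sec:idea} sketches the argument. Section~\ref{sec:maps} constructs the random perturbation and states the estimates on the resulting maps. Section~\ref{sec:renewal} derives a renewal equation for the transition operator. In Section~\ref{sec:cancel} we bound its terms and prove the main results. The estimates on orbits are proved in Section~\ref{sec:proofs}.

\section{The switching system}\label{sec:system}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge1$. Let $\Dc$ be one of the following groups, with the $C^\infty$ topology: all smooth diffeomorphisms of $M$; those preserving a given smooth volume, if $d\ge2$; or those preserving a given symplectic form. Fix a probability vector $p$ with at least two entries, all positive, and put $\bar p=\max_i p_i<1$. We consider two kinds of Markov chains $(X_t)_{t\ge0}$ on $M$.

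\smallskip
{\it System A.} Here $p=(p_1,\dots,p_m)$ and $f_1,\dots,f_m\in\Dc$. A transition takes $x$ to $f_i(x)$ with probability $p_i$. One may think of time-periodic vector fields, switched at multiples of the period.

\smallskip
{\it System B.} Here $p=(p_1,\dots,p_b)$. Let $u_1,u_2$ be smooth vector fields with flows $\Phi_1,\Phi_2$, and let $h>0$ and $g\in\Dc$. We follow $g_*u_2$ and $u_1$ in turn, with independent holding times equal to $jh$ with probability $p_j$. As in \cite{BHLM18}, we observe the process after every second switch. With
\[
f_1=\Phi_1^h,\qquad f_2=g\circ\Phi_2^h\circ g^{-1},
\]
a transition takes $x$ to $f_1^{S'}f_2^{S}(x)$, where $S,S'$ are independent with law $p$.

In System B we always assume that both flows are {\it tame}: there is $C$ such that, for all $k\ge1$ and $\eta>0$, the set $\{x:\dist(\Phi_i^{kh}x,x)\le\eta\}$ can be covered by $C^k$ balls of radius $\eta$. Tameness is preserved by smooth conjugacy. A nonzero constant field $u$ on $\T^d$ is tame for Lebesgue almost every $h$, because then $\dist(khu,\Z^d)\ge C^{-k}$. The gradient of a Morse function is tame for every $h$, because the set in question lies within $C\eta$ of the critical points.

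\smallskip
In Section~\ref{sec:maps} we construct a random element of $\Dc$ whose law has compact support in an arbitrarily small neighborhood of the identity. Let $g_1,g_2,\dots$ be independent copies of it. A property holds for {\it almost every} System A if, for all $a_i,a_i'\in\Dc$, it holds almost surely for $f_i=a_i\circ g_i\circ a_i'$. For fixed $u_1,u_2,h$, it holds for almost every System B if, for all $a_1,a_1'\in\Dc$, it holds almost surely for $g=a_1\circ g_1\circ a_1'$. This is the two-sided version of prevalence \cite{Chr72,HSY92}. Such a property holds on a dense subset of $\Dc^m$, respectively of $\Dc$.

Write $P\phi(x)=\E_x\phi(X_1)$ and $\|\phi\|_{\Lip}=\|\phi\|_\infty+\Lip(\phi)$. A probability measure $\mu$ is {\it invariant}, or stationary, if $\mu P=\mu$. A point is {\it accessible} if each of its neighborhoods is reached with positive probability from every initial point.

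\begin{theorem}\label{thm:main}
For almost every System A and almost every System B, there are constants $C,\gamma>0$ and an integer $D\ge1$ such that the following hold.
\begin{enumerate}[(i)]
\item There are finitely many ergodic invariant measures $\mu_1,\dots,\mu_r$, and their supports are pairwise disjoint.
\item There are H\"older continuous functions $\pi_j\ge0$ with $\sum_j\pi_j=1$ such that, for every initial point $x$, the measures $\frac1t\sum_{s<t}\delta_{X_s}$ converge weakly to $\mu_j$ with probability $\pi_j(x)$.
\item For all Lipschitz $\phi$, all $x\in M$ and all $t\ge0$,
\[
\Big|\frac1D\sum_{s=t}^{t+D-1}P^s\phi(x)-\sum_{j=1}^r\pi_j(x)\int\phi\,d\mu_j\Big|\le Ce^{-\gamma t}\|\phi\|_{\Lip}.
\]
\item For all Lipschitz $\phi$, all $x,y\in M$ and all $t\ge0$,
\[
|P^t\phi(x)-P^t\phi(y)|\le C\dist(x,y)^\gamma\|\phi\|_\infty+Ce^{-\gamma t}\|\phi\|_{\Lip}.
\]
\end{enumerate}
\end{theorem}

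\begin{corollary}\label{cor:unique}
For almost every system of either kind, the following hold. If there is an accessible point, the invariant measure is unique. If all $f_i$ preserve a common smooth volume, then $r=1$ and one can take $D=1$. In that case the law of $X_t$ converges exponentially fast to normalized volume, uniformly in the initial point.
\end{corollary}

\begin{theorem}\label{thm:smooth}
For every integer $k\ge0$ there is $\kappa>0$, depending only on $k$, $d$ and $p$, such that the following holds for almost every system of either kind. If all $f_i^{\pm1}$ have Lipschitz constants at most $e^\kappa$, then every invariant measure has a $C^k$ density.
\end{theorem}

In System B the hypothesis of Theorem~\ref{thm:smooth} holds when switching is fast, namely when $h\|\nabla u_1\|_\infty$ and $h\|\nabla(g_*u_2)\|_\infty$ are at most $\kappa$.

\begin{remark}\rm
Rational translations of a torus show that neither theorem holds for every system. Anosov diffeomorphisms show that Theorem~\ref{thm:main} fails on an open set if there is only one map. The cases $r>1$ and $D>1$ occur on open sets: take all $f_i$ close to a map with several sinks, or with an attracting cycle.
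\end{remark}

All three statements are proved in Section~\ref{sec:cancel}.

\section{The basic idea}\label{sec:idea}

Cover $M$ by balls of radius $\delta$, and perturb each map on each ball by an independent random translation of size $\eps\ll\delta$. These translations are chosen once and for all, so they provide no smoothing. Let $B$ be the operator of $n$ steps of the chain in which, for the last step only, the translations are sampled again. Write
\[
P^n=B+E .
\]
By integration by parts, $B$ maps bounded functions to smooth ones. The error $E$ is not small on bounded functions. Iterating the decomposition gives
\[
P^{nk}=\sum_{j<k}E^jB\,P^{n(k-j-1)}+E^k .
\]

The key fact is that $E^k$, as an operator from Lipschitz to bounded functions, has norm at most $e^{-cnk}$. To see why, expand a high moment of $E^k\phi(x)$ as a signed sum over trajectories. If the last step of some block takes place in a ball that is visited at no other time, the frozen and fresh versions of that step cancel exactly. Hence every block must end in a ball that is visited twice, and each such coincidence has probability exponentially small in $n$.

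For bounded $\phi$, the function $E^jB\phi$ is thus exponentially small, while its Lipschitz constant is at most exponentially large. These functions are summable in a H\"older norm with small exponent, however strongly the maps expand or contract. A given scale $\delta$ can be used only for a limited time, so we pass to finer scales as the expansion proceeds.

\section{Estimates on the deterministic maps}\label{sec:maps}

We first construct the random element of $\Dc$. Let $\ell_0$ be large. For each {\it level} $\ell\ge\ell_0$ put
\[
\delta=\delta_\ell=2^{-\ell},\qquad \eps=\eps_\ell=\ell^{-\ell},
\]
and choose a maximal $\delta$-separated set $\mathcal Z_\ell\subset M$. Fix a finite atlas, consisting of volume-preserving or Darboux charts when $\Dc$ requires it. For $z\in\mathcal Z_\ell$, take a chart containing a ball of fixed radius about $z$, and translate its coordinates $y$ so that $y(z)=0$. Let $\chi$ be a cutoff equal to $1$ on $B(z,4\delta)$ and supported in $B(z,5\delta)$, with $\|\chi\|_{C^R}\le C_R\delta^{-R}$ for all $R$.

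There are vector fields $V_{z,1},\dots,V_{z,d}$ with flows in $\Dc$ which are supported in $B(z,5\delta)$, equal $\partial_1,\dots,\partial_d$ on $B(z,4\delta)$, and have $C^R$ norms at most $C_R\delta^{-R}$. For the three groups we take, respectively, $\chi\partial_j$; the field $\partial_k(\chi y_k)\partial_j-\partial_j(\chi y_k)\partial_k$ with some $k\ne j$; and the Hamiltonian field of a suitable $\pm\chi y_k$. For $\xi$ in the unit ball of $\R^d$, let $\Psi_z(\xi)$ be the time-one map of $\eps\sum_j\xi_jV_{z,j}$. On $B(z,3\delta)$ it is the translation by $\eps\xi$.

Let $\theta_{\ell,z}$ be independent random vectors with a common smooth density $\varrho$ supported in the unit ball. Let $\Psi_\ell$ be the composition of the maps $\Psi_z(\theta_{\ell,z})$, $z\in\mathcal Z_\ell$, in a fixed order. The balls $B(z,7\delta)$ have bounded overlap, and each factor moves points by $O(\eps)$. Thus a point $x$ stays within $C\eps<\delta/2$ of its initial position while the factors are applied. Consequently $\Psi_\ell^{\pm1}(x)$ depends only on the variables $\theta_{\ell,z}$ with $\dist(x,z)<6\delta$. We say that it {\it reads} these variables.

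For each $R$, the maps $\Psi_\ell^{\pm1}$ are within $O(\eps_\ell\delta_\ell^{-R})$ of the identity in $C^R$ as $\ell\to\infty$, and these bounds are summable. Hence $\Psi_\ell\circ\dots\circ\Psi_{\ell_0}$ converges in $\Dc$, uniformly in all the variables. The limit is our random element. All compositions of consecutive factors lie in one compact subset of $\Dc$.

From now on fix the maps $a_i,a_i'$ of Section~\ref{sec:system}. Constants are uniform in the random variables unless they occur in an almost sure statement. We let $L\ge2$ bound the Lipschitz constants of the $f_i$, of the transition maps, of the step maps and the maps $\alpha,\beta$ below, and of their inverses. We set $b=1$ in System A and $m=2$ in System B. Let $F$ be the free group on $m$ generators, and let $w\mapsto f_w$ be the homomorphism sending the $i$th generator to $f_i$. A word is {\it positive} if it contains no inverse of a generator.

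Fix a level $\ell$. The {\it level-$\ell$ variables} are the variables $\theta_{\ell,z}$ of all the copies $g_i$ in use. A bar over a map means that these variables have been set to zero. We divide a trajectory into {\it steps}, and give the $s$th step a {\it site} $Y_s\in M$ and a word $w_s\in F$.

In System A a step is a transition. Its site is its starting point, and its word is the generator applied. In System B a transition consists of two steps. The first applies $\Phi_2^{Sh}\circ g^{-1}$. Its site is its starting point, and its word is the $S$th power of the second generator. The second applies $\Phi_1^{S'h}\circ g$. Its site is the image of its starting point under $\bar g$, and its word is the $S'$th power of the first generator.

Every step applies a map $\alpha\circ\Psi_\ell^{\pm1}\circ\beta$, where $\Psi_\ell$ belongs to one of the copies $g_i$, and $\alpha,\beta$ do not depend on the level-$\ell$ variables. We will sometimes use different values of these variables in different steps. Whatever values are used, the following hold.
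\begin{enumerate}[(S1)]
\item If two steps read a common variable, their sites are at most $C_0\delta$ apart, where $C_0=12L$.
\item Consecutive sites satisfy $\dist(Y_{s+1},\bar f_{w_s}Y_s)\le C\eps$.
\item The $w_s$ are independent nonempty positive words of length at most $b$. A product $w_{s+u-1}\cdots w_s$ takes no value with probability greater than $\bar p^{\,u}$.
\end{enumerate}
To check (S1) in System B, write $g=\alpha\circ\Psi_\ell\circ\beta$. A step of either kind with site $Y$ reads the variables with $\dist(\alpha^{-1}Y,z)<6\delta$.

The next lemma takes the place of integration by parts in the switching times.

\begin{lemma}\label{lm:ibp}
Let $\alpha,\beta$ range over a compact set of diffeomorphisms. The random point $\alpha\circ\Psi_\ell^{\pm1}\circ\beta(x)$ has a density $a(x,\cdot)$, and
\[
\|a\|_{C^R(M\times M)}\le C_R\,\eps^{-d-R},\qquad R\ge0.
\]
\end{lemma}

\bpf Given $x_0$, choose $z\in\mathcal Z_\ell$ within $\delta$ of $\beta x_0$, and condition on all variables except $\xi=\theta_{\ell,z}$. The map becomes $\alpha'\circ\Psi_z(\pm\xi)\circ\beta'$, with $\alpha',\beta'$ in a fixed compact set and $\beta'x\in B(z,2\delta)$ for $x$ near $x_0$. In the chart at $z$,
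\[
\int\phi\big(\alpha'(\beta'x\pm\eps\xi)\big)\varrho(\xi)\,d\xi
=\int\phi(\alpha'y)\,\eps^{-d}\varrho\Big(\pm\frac{y-\beta'x}{\eps}\Big)\,dy .
\]
Derivatives now fall on $\varrho$ and on smooth changes of coordinates, and each costs at most a factor $C/\eps$. Averaging over the other variables preserves the bounds. \epf

We also need to know that trajectories spread out. Call a tuple $f$ {\it $(n,\eta)$-free} if any two elements $v,w\in F$ of length at most $n$ commute whenever there is a point that both $f_v$ and $f_w$ move by at most $\eta$.

\begin{lemma}\label{lm:free}
In either system, almost surely, $f$ is $(n,\eta_n)$-free for all large $n$, where $\eta_n=\exp(-\exp(\log^4n))$.
\end{lemma}

At level $\ell$ we use the parameters
\[
n=n_\ell=2\lceil\log^2\ell\rceil,\qquad N=2bn,\qquad \Delta=\delta^{2/3}.
\]
They are chosen so that $\log\ell=o(n)$ and $L^N=\delta^{-o(1)}$. Moreover $\exp(\log^4(2N))=o(\ell)$, so $\delta^{1/2}+CL^{2N}\eps\le\eta_{2N}$ for large $\ell$. By Lemma~\ref{lm:free}, almost surely, for all large $\ell$,
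\begin{equation}\label{eq:good}
\bar f\ \text{ is }\ (2N,\delta^{1/2})\text{-free}.
\end{equation}
This event does not depend on the level-$\ell$ variables.

\begin{lemma}\label{lm:count}
Let $\ell$ be large, assume \eqref{eq:good}, and let $x,y\in M$.
\begin{enumerate}[(a)]
\item At most $4N+1$ words $w$ of length at most $N$ satisfy $\dist(\bar f_wx,y)\le\Delta$.
\item At most $4N(N+1)$ positive words $w$ of length at most $N$ have a proper, possibly empty, suffix $w'$ with $\dist(\bar f_wx,\bar f_{w'}x)\le\Delta$.
\end{enumerate}
\end{lemma}

Lemmas~\ref{lm:free} and~\ref{lm:count} are proved in Section~\ref{sec:proofs}.

\section{A renewal equation for the transition operator}\label{sec:renewal}

A {\it block} of level $\ell$ consists of $n_\ell$ steps. It contains $\tau_\ell$ transitions, where $\tau_\ell=n_\ell$ in System A and $\tau_\ell=n_\ell/2$ in System B. Let $B_\ell$ be the Markov operator of a block whose last step uses an independent copy of the level-$\ell$ variables, averaged over that copy. Put $E_\ell=P^{\tau_\ell}-B_\ell$. Then
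\begin{equation}\label{eq:trivial}
\|E_\ell\phi\|_\infty\le2\|\phi\|_\infty,\qquad
\|E_\ell\phi\|_{\Lip}\le2L^{\tau_\ell}\|\phi\|_{\Lip},
\end{equation}
and Lemma~\ref{lm:ibp} gives
\begin{equation}\label{eq:B}
\|B_\ell\phi\|_{\Lip}\le CL^{n_\ell}\eps_\ell^{-d-1}\|\phi\|_\infty .
\end{equation}

Given a starting level $\ell_*\ge\ell_0$, list the levels $\ell_*,\ell_*^2,\ell_*^4,\ell_*^8,\dots$, repeating each level $\ell$ exactly $\ell^4$ times. Denote this sequence by $\ell(1),\ell(2),\dots$, and put
\[
E_{(j)}=E_{\ell(j)},\qquad B_{(j)}=B_{\ell(j)},\qquad t_j=\tau_{\ell(1)}+\dots+\tau_{\ell(j)},\qquad t_0=0 .
\]
Beyond the first level we have $j>\ell(j)^2$. Hence, as $j\to\infty$,
\begin{equation}\label{eq:small}
j+n_{\ell(j)}+\log(1/\eps_{\ell(j)})=o(t_j).
\end{equation}
Let $t_j''$ be the contribution of the level $\ell(j)$ to $t_j$, and let $t_j'$ be that of the preceding level. All earlier levels together have $O(\ell(j))$ blocks, while the preceding level has $\ell(j)^2$. Therefore
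\begin{equation}\label{eq:two}
t_j'+t_j''=(1-o(1))\,t_j .
\end{equation}

\begin{lemma}\label{lm:renewal}
Let $K_j=E_{(1)}\cdots E_{(j-1)}B_{(j)}$. For $t_j\le t<t_{j+1}$, let $R_t=E_{(1)}\cdots E_{(j)}P^{t-t_j}$. Then
\[
P^t=\sum_{j\ge1:\ t_j\le t}K_jP^{t-t_j}+R_t,\qquad t\ge0 .
\]
\end{lemma}

\bpf For $t\ge t_j$ we have $P^{t-t_{j-1}}=(B_{(j)}+E_{(j)})P^{t-t_j}$. Multiply on the left by $E_{(1)}\cdots E_{(j-1)}$ and sum the resulting telescoping identities. \epf

\section{Regularity through cancellation}\label{sec:cancel}

The main estimate is the following.

\begin{theorem}\label{thm:cancel}
There is $c>0$, depending only on $d$ and $p$, such that almost surely, for all large $\ell$, all $1\le k\le\ell^4$ and all Lipschitz $\phi$,
\[
\|E_\ell^k\phi\|_\infty\le e^{-ckn_\ell}\|\phi\|_{\Lip}.
\]
\end{theorem}

For its proof, fix a large $\ell$, and fix the variables of all other levels so that \eqref{eq:good} holds. Fix also $x\in M$ and $1\le k\le\ell^4$, and put $q=2\ell$. We run $q$ walks from $x$, one after another, with independent words. Each walk consists of $k$ blocks of level $\ell$. Number all their steps consecutively by $s=1,\dots,T$, where $T=qkn$. Note that $\log T=o(n)$.

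The last step of each block is called {\it marked}. Thus the marked steps are the $qk$ multiples of $n$. A {\it partner} of a step $s$ is a step $s'\ne s$, in any of the walks, with $\dist(Y_s,Y_{s'})\le C_0\delta$. A step without a partner is {\it isolated}.

\subsection{Repeated visits}

\begin{lemma}\label{lm:collision}
Prescribe arbitrary values of the level-$\ell$ variables for each step, so that only the words are random. For large $\ell$, the probability that no marked step is isolated is at most $2^{-qk}e^{-c_1T}$, where $c_1>0$ depends only on $p$.
\end{lemma}

\bpf The site $Y_s$ is a function of $w_1,\dots,w_{s-1}$. If $s$ and $s+u$ belong to the same walk and $0\le u\le2n$, then (S2) gives
\begin{equation}\label{eq:shadow}
\dist(Y_{s+u},\bar f_{w_{s+u-1}\cdots w_s}Y_s)\le CL^N\eps\le\delta .
\end{equation}
By Lemma~\ref{lm:count}(a) and (S3), for any point $y$ determined by $w_1,\dots,w_{s-1}$,
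\begin{equation}\label{eq:nc}
\mathbf P\big(\dist(Y_{s+u},y)\le\Delta/2\ \big|\ w_1,\dots,w_{s-1}\big)\le(4N+1)\bar p^{\,u}.
\end{equation}
Choose $\kappa_0\in(0,1/2)$ with $(2m)^{b\kappa_0}\le\bar p^{\,-1/2}$. Put $\rho=\lfloor\kappa_0n\rfloor$ and $\omega=\bar p^{\,\kappa_0n/2}$. We sort the marked steps $s$ that have a partner into three types. Recall that the block of $s$ begins with step $s-n+1$.

\smallskip
{\it Type 1: $s$ has a partner $s'$ in the same walk with $|s-s'|<n$.} By \eqref{eq:shadow}, the word $w_{\max(s,s')-1}\cdots w_{s-n+1}$ is one of those counted in Lemma~\ref{lm:count}(b) for the point $Y_{s-n+1}$. It has between $n-1$ and $2n-2$ factors. Given $w_1,\dots,w_{s-n}$, this has probability at most $4nN(N+1)\bar p^{\,n-1}\le\omega$. The event is determined by $w_1,\dots,w_{s+n-2}$. Hence, for $J$ given marked steps with $s/n$ of the same parity, the probability that all have type 1 is at most $\omega^J$.

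\smallskip
{\it Type 2: $\dist(Y_s,\bar f_wY_j)\le\Delta/2$ for some $j\le s-n+1$ and some $w\in F$ of length at most $b\rho$.} By \eqref{eq:nc}, given $w_1,\dots,w_{s-n}$, this condition has probability at most
\[
T(2m)^{b\rho+1}(4N+1)\bar p^{\,n-1}\le\omega .
\]
It is determined by $w_1,\dots,w_{s-1}$. So $J$ given marked steps all have type 2 with probability at most $\omega^J$.

\smallskip
{\it Type 3: $s$ has neither of the previous types.} Choose a partner $s'$. Then $s'>s$, since an earlier partner would give type 1 or type 2. The steps $s'-\rho,\dots,s'$ lie in one walk. Otherwise \eqref{eq:shadow} would place $Y_{s'}$ within $\delta$ of $\bar f_wY_1$ for some $w$ of length at most $b\rho$, and $s$ would have type 2. It follows that $s'-\rho>s$: this is now clear if $s$ and $s'$ lie in different walks, and otherwise $s'\ge s+n$.

If $s_1<s_2$ both have type 3, their chosen partners satisfy $|s_1'-s_2'|\ge\rho$. Indeed, closer partners would lie in one walk, and \eqref{eq:shadow} would give $w\in F$ of length at most $b\rho$ with
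\[
\dist(Y_{s_2},\bar f_wY_{s_1})\le CL^N\delta\le\Delta/2 .
\]
Since $s_1\le s_2-n$, the step $s_2$ would have type 2.

Now fix $J$ marked steps, and fix partners for them subject to these restrictions. There are at most $T^J$ ways to choose the partners. The intervals $[s'-\rho,s')$ are disjoint, and $Y_s$ is known at the start of the corresponding interval. We may therefore apply \eqref{eq:nc} successively, in increasing order of $s'$. The probability that all $J$ steps have type 3 is at most $(T(4N+1)\bar p^{\,\rho})^J\le\omega^J$.

\smallskip
Splitting type 1 by parity gives four classes. If no marked step is isolated, some class has at least $qk/4$ members. This has probability at most $4\cdot2^{qk}\omega^{qk/4}$. Since $n\to\infty$, the lemma follows with $c_1=\frac1{10}\kappa_0\log(1/\bar p)$. \epf

\subsection{Cancellation}

Let $\E_\ell$ denote expectation over the level-$\ell$ variables.

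\begin{lemma}\label{lm:moment}
If $\psi:M\to[-1,1]$ is a Borel function not depending on the level-$\ell$ variables, then
\[
\E_\ell\big[(E_\ell^k\psi(x))^q\big]\le e^{-c_1T}.
\]
\end{lemma}

\bpf Let $\theta$ be the family of level-$\ell$ variables, and let $\theta^{(1)},\dots,\theta^{(T)}$ be independent copies of it. For a set $\sigma$ of marked steps, run the $q$ walks using $\theta^{(s)}$ at each step $s\in\sigma$ and $\theta$ at all other steps. Let $W_\sigma$ be the product of the values of $\psi$ at the $q$ endpoints. Expanding each factor $E_\ell=P^{\tau_\ell}-B_\ell$, we get
\begin{equation}\label{eq:signed}
\E_\ell\big[(E_\ell^k\psi(x))^q\big]=\sum_\sigma(-1)^{|\sigma|}\,\E W_\sigma .
\end{equation}

We couple the walks for different $\sigma$ by sampling each coordinate of $\theta$ only when it is first needed. A step $s\in\sigma$ still uses $\theta^{(s)}$. When a step $s\notin\sigma$ reads a coordinate, it takes the value from $\theta^{(s_0)}$, where $s_0\le s$ is the first step outside $\sigma$ that reads this coordinate. The set of coordinates read at step $s$ is determined by $w_s$ and the earlier steps, so it is independent of $\theta^{(s)}$. Hence, for each fixed $\sigma$, the new construction gives the words and the walks the same joint law as the original one.

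Fix the words and all $\theta^{(s)}$. Suppose a marked step $s$ is isolated in the walks built from $\sigma$. We claim that $\sigma\mathbin{\triangle}\{s\}$ produces exactly the same walks. The steps before $s$ are unaffected. By (S1), no earlier step has read a coordinate read at $s$, so step $s$ uses $\theta^{(s)}$ in both cases. By induction and (S1), each later step starts at the same point, reads no coordinate read at $s$, and therefore receives the same values.

Thus, changing the membership in $\sigma$ of the first isolated marked step is an involution on the sets $\sigma$ for which such a step exists. It preserves $W_\sigma$ and reverses the sign. These terms cancel in \eqref{eq:signed}, leaving
\[
\E_\ell\big[(E_\ell^k\psi(x))^q\big]\le\sum_\sigma\mathbf P(\text{no marked step is isolated for }\sigma).
\]
Each probability on the right can be computed in the original construction. There we condition on $\theta$ and all $\theta^{(s)}$, and apply Lemma~\ref{lm:collision}. There are $2^{qk}$ sets $\sigma$. \epf

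\medskip
\bpf[Proof of Theorem~\ref{thm:cancel}] Put $t=kn$ and $\eta=e^{-c_1t/(2d+2)}$. Partition $M$ into at most $C\eta^{-d}$ Borel sets $A$ of diameter at most $\eta$. Choose an $\eta L^{-t}$-dense set $\mathcal N\subset M$ with at most $e^{Ct}$ points. Since $q=2\ell$ is even, Lemma~\ref{lm:moment} and Markov's inequality show that
\begin{equation}\label{eq:cell}
|E_\ell^k\mathbf 1_A(x)|\le e^{-c_1t/2}=\eta^{d+1}
\end{equation}
fails with conditional probability at most $e^{-c_1\ell t}$. Sum over $A$, over $x\in\mathcal N$ and over $k\le\ell^4$. For large $\ell$, the probability that \eqref{eq:good} holds and some instance of \eqref{eq:cell} fails is at most $e^{-\ell}$. By the Borel--Cantelli lemma, almost surely all instances hold for all large $\ell$.

Let $\|\phi\|_{\Lip}\le1$. Approximate $\phi$ within $\eta$ by a function that is constant on each $A$. Then \eqref{eq:trivial} and \eqref{eq:cell} give $|E_\ell^k\phi|\le(C+2^k)\eta$ on $\mathcal N$. Since $\Lip(E_\ell^k\phi)\le2^kL^t$, we obtain $\|E_\ell^k\phi\|_\infty\le(C+2^{k+1})\eta$. As $k=t/n$ and $n\to\infty$, the theorem holds with $c=c_1/(2d+3)$. \epf

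\subsection{Invariant measures and convergence}

From here on the system is fixed, and $\ell_*$ is so large that the estimate of Theorem~\ref{thm:cancel} holds for all $\ell\ge\ell_*$.

\begin{lemma}\label{lm:terms}
There are $C>0$ and $\gamma\in(0,1)$ such that
\[
\|K_j\phi\|_{C^\gamma}\le Ce^{-\gamma t_j}\|\phi\|_\infty,\qquad
\|R_t\phi\|_\infty\le Ce^{-\gamma t}\|\phi\|_{\Lip}.
\]
\end{lemma}

\bpf In the product $E_{(1)}\cdots E_{(j)}$, apply Theorem~\ref{thm:cancel} either to the last level or to the preceding one, and apply \eqref{eq:trivial} to all other factors. This gives
\[
\|E_{(1)}\cdots E_{(j)}\phi\|_\infty\le2^j\min\big\{e^{-ct_j''},\ e^{-ct_j'}L^{t_j''}\big\}\|\phi\|_{\Lip}.
\]
Use the second bound if $t_j''\log L\le ct_j'/2$, and the first otherwise. By \eqref{eq:small} and \eqref{eq:two}, the right side is at most $Ce^{-c_2t_j}\|\phi\|_{\Lip}$ for some $c_2>0$. The estimate for $R_t$ follows, because $t_{j+1}-t_j=o(t_j)$. Using also \eqref{eq:B} and \eqref{eq:small}, we get
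\[
\|K_j\phi\|_\infty\le e^{-c_2t_j+o(t_j)}\|\phi\|_\infty,\qquad
\|K_j\phi\|_{\Lip}\le L^{t_j}e^{o(t_j)}\|\phi\|_\infty .
\]
Now apply $\|\psi\|_{C^\gamma}\le C\|\psi\|_\infty^{1-\gamma}\|\psi\|_{\Lip}^\gamma$ with $\gamma$ small. \epf

\medskip
\bpf[Proof of Theorem~\ref{thm:main}] Part (iv) follows from Lemmas~\ref{lm:renewal} and~\ref{lm:terms}, since $P$ does not increase the supremum norm.

For the other parts we use complex-valued functions and the series
\[
U(\zeta)=\sum_{t\ge0}\zeta^tP^t,\qquad K(\zeta)=\sum_{j\ge1}\zeta^{t_j}K_j,\qquad R(\zeta)=\sum_{t\ge0}\zeta^tR_t .
\]
Lemma~\ref{lm:renewal} says that $(I-K(\zeta))U(\zeta)=R(\zeta)$ for $|\zeta|<1$. By Lemma~\ref{lm:terms}, $K(\zeta)$ is a holomorphic family of compact operators on $C(M)$ for $|\zeta|<e^\gamma$, and $K(0)=0$. The analytic Fredholm theorem \cite{Ste68} states that, for such a family, $(I-K(\zeta))^{-1}$ is meromorphic as soon as it exists at one point. Hence $U(\zeta)$, viewed as an operator from Lipschitz functions to $C(M)$, extends meromorphically to $|\zeta|<e^\gamma$. Its poles on the unit circle are simple, because $\|U(\zeta)\|\le(1-|\zeta|)^{-1}$ inside the circle. After decreasing $\gamma$, Cauchy's formula gives a finite subset $\Sigma$ of the unit circle and nonzero operators $\Pi_\lambda$ with
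\begin{equation}\label{eq:expansion}
\Big\|P^t\phi-\sum_{\lambda\in\Sigma}\lambda^t\Pi_\lambda\phi\Big\|_\infty\le Ce^{-\gamma t}\|\phi\|_{\Lip}.
\end{equation}

Lipschitz functions are dense in $C(M)$. So for every continuous $\phi$ and $|\lambda|=1$, the averages $\frac1t\sum_{s<t}\lambda^{-s}P^s\phi$ converge uniformly. The limit is zero if $\lambda\notin\Sigma$. If $\lambda\in\Sigma$, it extends $\Pi_\lambda$ to a projection of $C(M)$ onto $\ker(P-\lambda)$. By (iv) this projection is bounded from $C(M)$ to $C^\gamma(M)$. It is therefore compact, and so has finite rank.

Let $\lambda\in\Sigma$ and $P\phi=\lambda\phi$ with $\phi\ne0$. Let $M_\phi$ be the set where $|\phi|$ is maximal. By strict convexity of the disc, every transition map $f$ satisfies $\phi\circ f=\lambda\phi$ on $M_\phi$, and thus maps $M_\phi$ into itself. Hence $P^t(\phi^k)=\lambda^{kt}\phi^k$ on $M_\phi$, which forces $\lambda^k\in\Sigma$ for all $k\ge1$. So there is $D\ge1$ with $\lambda^D=1$ for all $\lambda\in\Sigma$.

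Every invariant measure satisfies $\mu=\mu\Pi_1$, so the invariant measures span a finite-dimensional space. Distinct ergodic measures are mutually singular and hence linearly independent. Thus there are finitely many, say $\mu_1,\dots,\mu_r$. For each $x$, the functional $\phi\mapsto\Pi_1\phi(x)$ is an invariant probability measure, which we write as $\sum_j\pi_j(x)\mu_j$. Averaging \eqref{eq:expansion} over $D$ consecutive times proves (iii).

Choose continuous $\phi_j$ with $\int\phi_j\,d\mu_i=\delta_{ij}$. Then $\pi_j=\Pi_1\phi_j$ is H\"older continuous, $P\pi_j=\pi_j$, and $\int\pi_j\,d\mu_i=\delta_{ij}$. Since $0\le\pi_j\le1$, we have $\pi_j=\delta_{ij}$ on the support of $\mu_i$. This proves (i).

For continuous $\phi$, the variables $\phi(X_{s+1})-P\phi(X_s)$ are bounded martingale differences. As in \cite{Bre60}, it follows that almost surely every limit point $\nu$ of the empirical measures is invariant, say $\nu=\sum_j\nu_j\mu_j$. The bounded martingale $\pi_j(X_t)$ converges almost surely to a limit $Z_j$. Then
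\[
\nu_j=\int\pi_j\,d\nu=Z_j,\qquad Z_j(1-Z_j)=\int\pi_j(1-\pi_j)\,d\nu=0 .
\]
Thus the limit point is unique and is one of the $\mu_j$. It equals $\mu_j$ with probability $\E_xZ_j=\pi_j(x)$, which proves (ii). \epf

\medskip
\bpf[Proof of Corollary~\ref{cor:unique}] An accessible point lies in the support of every invariant measure, so (i) gives $r=1$. If volume is invariant, the disjoint closed supports of the $\mu_j$ cover the connected manifold $M$, so again $r=1$. In this case let $P\phi=\lambda\phi$ with $\lambda\in\Sigma$ and $\phi\ne0$. The compact forward invariant set $M_\phi$ carries an invariant measure, so $M_\phi=M$. Then $P(\phi^D)=\phi^D$, and $\phi^D$ is constant because $r=1$. By connectedness $\phi$ is constant, and $\Sigma=\{1\}$. \epf

\subsection{Smoothness}

For densities we run the expansion from the other end.

\medskip
\bpf[Proof of Theorem~\ref{thm:smooth}] Put $s=d+k+1$, so that $H^s\subset C^1\cap C^k$. Let $L_0=e^{3b\kappa}$, with $\kappa>0$ chosen so that $L_0^{3s+d+1}<e^{c/3}$. As $\ell\to\infty$, resampling the level-$\ell$ variables changes a transition map by a vanishing amount in $C^1$. So for large $\ell_*$, all transition maps that occur in the operators $E_{(j)}$, and their inverses, are $L_0$-Lipschitz. In particular \eqref{eq:trivial} holds with $L_0$ in place of $L$. By \eqref{eq:two}, one of $t_j',t_j''$ exceeds $t_j/3$ for large $j$. Theorem~\ref{thm:cancel} then gives
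\begin{equation}\label{eq:reverse}
\|E_{(j)}\cdots E_{(1)}\phi\|_\infty\le2^jL_0^{t_j}e^{-ct_j/3}\|\phi\|_{\Lip}.
\end{equation}

Let $\mu$ be invariant, and put $\nu_j=\mu B_{(j)}E_{(j-1)}\cdots E_{(1)}$. Since $\mu=\mu B_{(j)}+\mu E_{(j)}$ for every $j$, induction gives
\[
\mu=\nu_1+\dots+\nu_j+\mu E_{(j)}\cdots E_{(1)} .
\]
By \eqref{eq:reverse}, $\mu=\sum_j\nu_j$ in $H^{-s}$, and $\|\nu_j\|_{H^{-s}}\le L_0^{t_j}e^{-ct_j/3+o(t_j)}$.

By Lemma~\ref{lm:ibp} and \eqref{eq:small}, $\mu B_{(j)}$ has a density whose $H^{3s}$ norm is at most $e^{o(t_j)}$. Let $Q$ be the push-forward of densities under one of the transition maps above. The chain rule gives
\[
\|\nabla^iQ\psi\|_{L^2}\le L_0^{i+d}\|\nabla^i\psi\|_{L^2}+C\sum_{i'<i}\|\nabla^{i'}\psi\|_{L^2},\qquad 0\le i\le3s .
\]
This system of inequalities is triangular. So a product of $t$ such operators has norm at most $C(1+t)^{3s}L_0^{(3s+d)t}$ on $H^{3s}$. It follows that $\|\nu_j\|_{H^{3s}}\le L_0^{(3s+d)t_j}e^{o(t_j)}$. Therefore
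\[
\|\nu_j\|_{H^s}^2\le C\|\nu_j\|_{H^{-s}}\|\nu_j\|_{H^{3s}}\le\big(L_0^{3s+d+1}e^{-c/3}\big)^{t_j}e^{o(t_j)},
\]
and $\sum_j\nu_j$ converges in $H^s\subset C^k$. \epf

\section{Proof of the estimates on the deterministic maps}\label{sec:proofs}

\subsection{Proof of Lemma~\ref{lm:free}}

A {\it graph} will mean a finite directed graph with edges labelled by $1,\dots,m$. Loops and multiple edges are allowed, and connectedness, degrees and cycles refer to the underlying undirected graph. The {\it rank} of a connected graph with $e$ edges and $v$ vertices is $e-v+1$. A graph is {\it folded} if no two edges with the same label have the same source or the same target. A {\it bicycle} is a connected folded graph of rank two in which all degrees are at least two. An {\it $\eta$-realization} of a graph assigns a point $x_v\in M$ to each vertex so that $\dist(f_ix_v,x_{v'})\le\eta$ for every edge from $v$ to $v'$ with label $i$.

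We recall some elementary facts from \cite{Sta83}. A label-preserving map between connected folded graphs is locally injective, and is injective on fundamental groups. If it is also surjective on fundamental groups, it is injective. A graph that is not folded can be {\it folded once} by identifying two offending edges together with their other endpoints. In an $\eta$-realization these endpoints are at most $2L\eta$ apart. Keeping one of their two positions, we obtain a $C\eta$-realization of the new graph.

\smallskip
{\it Step 1: separated bicycles do not occur.} Let $\mathcal B_\ell$ be the event that some bicycle with $e\le\ell$ edges has an $\eps_\ell^{2e}$-realization in which distinct vertices are more than $2C_0\delta_\ell$ apart. We show that $\sum_\ell\mathbf P(\mathcal B_\ell)<\infty$.

Condition on all levels other than $\ell$. Fix a bicycle with $e$ edges, and hence $e-1$ vertices. Put $\eta=\eps^{2e}$, and let $\mathcal N$ be a maximal $\eta$-separated subset of $M$. Moving the points $x_v$ to $\mathcal N$ gives a $C\eta$-realization in which distinct vertices are more than $C_0\delta$ apart.

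In System A there are at most $C^e\eta^{-d(e-1)}$ such placements. For a given placement, the conditions on different edges read disjoint sets of variables. Indeed, different labels use different copies $g_i$, and edges with the same label have distinct sources, to which (S1) applies. By Lemma~\ref{lm:ibp}, each condition has probability at most $C(\eta/\eps)^d$. The total probability is at most
\begin{equation}\label{eq:onegraph}
C^e\eta^d\eps^{-de}=(C\eps^d)^e .
\end{equation}

In System B we also choose $y_v\in\mathcal N$ within $\eta$ of $g^{-1}x_v$. An edge with label $1$ requires $\dist(\Phi_1^hx_v,x_{v'})\le C\eta$, and an edge with label $2$ requires $\dist(\Phi_2^hy_v,y_{v'})\le C\eta$. These conditions are not random. The $e_i$ edges with label $i$ divide the vertices into directed cycles and $e-1-e_i$ directed paths, possibly of length zero. The first point of a path has at most $C\eta^{-d}$ positions. The first point of a cycle of length $k$ is moved at most $C^k\eta$ by $\Phi_i^{kh}$, so by tameness it has at most $C^k$ positions, with a larger $C$. Each subsequent point has boundedly many positions. Thus there are at most $C^e\eta^{-d(e-2)}$ placements of all the $x_v$ and $y_v$. For each placement, the $e-1$ events $\dist(g^{-1}x_v,y_v)\le\eta$ are independent by (S1), and each has probability at most $C(\eta/\eps)^d$. We again obtain the bound \eqref{eq:onegraph}.

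There are at most $(me^2)^e$ bicycles with $e$ edges. So $\mathbf P(\mathcal B_\ell)\le\sum_{e=2}^{\ell}(C\ell^2\eps_\ell^d)^e$, which is summable in $\ell$. Almost surely only finitely many $\mathcal B_\ell$ occur.

\smallskip
{\it Step 2: a bicycle can be collapsed only a few times.} Let $G$ be a bicycle. Identify two distinct vertices, and then fold as long as possible. We get a folded graph $G^*$ and a label-preserving map $G\to G^*$ that is onto and not injective. All degrees in $G^*$ are at least two, and its rank is at least two.

If $G^*$ has rank two, we call it a {\it successor of the first kind} of $G$. Otherwise it contains a connected subgraph of rank three with all degrees at least two. This subgraph consists of at most six arcs joining its branch vertices. Deleting the longest arc leaves a graph with more edges than vertices. That graph contains a bicycle with at most $5/6$ as many edges as $G$, which we call a {\it successor of the second kind}.

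We claim that a chain of successors starting from a bicycle with at most $2n$ edges has length $O(\log^2n)$. Consider a stretch $G_0\to G_1\to\dots\to G_k$ of successors of the first kind, in which $G_k$ has more than half as many edges as $G_0$. It suffices to prove
\begin{equation}\label{eq:stretch}
k\le6\log_2(2n)+2,
\end{equation}
for then the number of edges shrinks by a factor $5/6$ within every $O(\log n)$ successions.

Let $Z_k$ consist of the vertices and edges of $G_k$ that have more than one preimage in $G_0$. It is a subgraph because $G_0$ is folded, and it is proper by the assumption on the numbers of edges. Let $Z_j$ be its preimage in $G_j$. The maps $G_j\to G_{j+1}$ send $Z_j$ onto $Z_{j+1}$, and are bijective between the complements. All the $G_j$ have the same Euler characteristic, so the same is true of all the $Z_j$.

In a proper subgraph of a bicycle, each component is a tree or contains exactly one cycle, and at most two components contain a cycle. The Euler characteristic of $Z_j$ is therefore its number of tree components, and this number is constant. The total number of components is nonincreasing in $j$, and so it drops at most twice.

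Consider a value of $j$ at which it does not drop. The components of $Z_j$ and $Z_{j+1}$ then correspond bijectively. A component with a cycle maps onto a component with a cycle, the first cycle covering the second. By counting, trees map onto trees. The map fails to be injective on some component of $Z_j$, so it is not surjective on the fundamental group of that component. Hence this component has a cycle, which covers its image at least twice. The product of the lengths of the cycles is thus at least halved in passing from $Z_j$ to $Z_{j+1}$. This product lies between $1$ and $(2n)^2$. So there are at most three runs of such values of $j$, each of length at most $2\log_2(2n)$. This proves \eqref{eq:stretch}.

\smallskip
{\it Step 3: conclusion.} Let $n$ be large, so that no $\mathcal B_\ell$ with $\ell\ge n$ occurs. Let $J=O(\log^2n)$ exceed the maximal length of a chain in Step 2. For $0\le j\le J$ put
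\[
l_j=n^{3(J+1-j)},\qquad \omega_j=\eps_{l_j}^{4n}=\exp(-4n\,l_j\log l_j).
\]
Since $\log l_j=O(\log^3n)$ and $l_j=n^3l_{j+1}$, for any fixed $C$ and all large $n$ we have
\begin{equation}\label{eq:scales}
C^n\eta_n\le\omega_0,\qquad C^n\delta_{l_j}\le\omega_{j+1}\quad(0\le j<J).
\end{equation}

Suppose that noncommuting words $v,w$ of length at most $n$ both move a point $x$ by at most $\eta_n$. Following the orbit of $x$ along them gives an $L\eta_n$-realization of a wedge of two loops spelling $v$ and $w$. Folding turns this wedge into a graph whose fundamental group is isomorphic to $\langle v,w\rangle$, which is free of rank two. After repeatedly removing vertices of degree one, we have a bicycle $G_0$ with at most $2n$ edges. By \eqref{eq:scales} it has an $\omega_0$-realization.

Suppose that a bicycle $G_j$ with at most $2n$ edges has an $\omega_j$-realization, where $j<J$. Since $\mathcal B_{l_j}$ does not occur, two distinct vertices lie within $2C_0\delta_{l_j}$ of each other. Identify them and fold. This yields a successor $G_{j+1}$ with a $C^n\delta_{l_j}$-realization, which is an $\omega_{j+1}$-realization by \eqref{eq:scales}. We obtain a chain of length $J$, contrary to Step 2. \epf

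\subsection{Proof of Lemma~\ref{lm:count}}

Let $\mathcal S$ be the set of $y\in F$ of length at most $2N$ such that $\bar f_y$ moves $x$ by at most $\delta^{1/2}$. By \eqref{eq:good} its elements commute pairwise, so they lie in a cyclic subgroup. The $k$th power of a nontrivial element has length at least $|k|$. Hence $|\mathcal S|\le4N+1$. For large $\ell$ we also have $2L^N\Delta\le\delta^{1/2}$.

If $w_0$ and $w$ both satisfy the condition in (a), then $w_0^{-1}w\in\mathcal S$. This proves~(a).

In (b), write $w=vw'$ with $v$ positive and nonempty. Then $y=(w')^{-1}w$ is one of at most $4N$ nontrivial elements of $\mathcal S$. When
\[
y^{N+1}=(w')^{-1}v^{N+1}w'
\]
is reduced, at most $N$ letters of the positive word $v^{N+1}w'$ are cancelled, all from its left end. So $w'$ is a suffix of the reduced form of $y^{N+1}$. Given $y$, there are thus at most $N+1$ choices of $w'$, and $w=w'y$ is determined by them. \epf

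\begin{thebibliography}{BHLM18}

\bibitem[Ara00]{Ara00} V. Ara\'ujo, Attractors and time averages for random maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000).

\bibitem[BH12]{BH12} Y. Bakhtin and T. Hurth, Invariant densities for dynamical systems with random switching, \emph{Nonlinearity} 25 (2012).

\bibitem[BHLM18]{BHLM18} Y. Bakhtin, T. Hurth, S. D. Lawley and J. C. Mattingly, Smooth invariant densities for random switching on the torus, \emph{Nonlinearity} 31 (2018); arXiv:1708.01390.

\bibitem[BM24]{BM24} P. G. Barrientos and D. Malicet, Mostly contracting random maps, preprint, 2024.

\bibitem[BLMZ15]{BLMZ15} M. Bena\"im, S. Le Borgne, F. Malrieu and P.-A. Zitt, Qualitative properties of certain piecewise deterministic Markov processes, \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 51 (2015).

\bibitem[BT22]{BT22} M. Bena\"im and O. Tough, Regularity of the stationary density for systems with fast random switching, arXiv:2212.03632.

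\bibitem[BT23]{BT23} M. Bena\"im and O. Tough, On invariant distributions of Feller Markov chains with applications to dynamical systems with random switching, arXiv:2310.17543.

\bibitem[BZ26]{BZ26} T. B\'enard and Z. Zhang, Rigidity and equidistribution of random walks by diffeomorphisms near the conservative regime, arXiv:2605.27008.

\bibitem[Ber16]{Ber16} P. Berger, Generic family with robustly infinitely many sinks, \emph{Invent. Math.} 205 (2016).

\bibitem[Bor20]{Bor20} C. Bordenave, A new proof of Friedman's second eigenvalue theorem and its extension to random lifts, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

\bibitem[Bou12]{Bou12} J. Bourgain, Finitely supported measures on $SL_2(\R)$ which are absolutely continuous at infinity, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 2050, Springer, 2012.

\bibitem[Bre60]{Bre60} L. Breiman, The strong law of large numbers for a class of Markov chains, \emph{Ann. Math. Statist.} 31 (1960).

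\bibitem[BEFR26]{BEFR26} A. Brown, A. Eskin, S. Filip and F. Rodriguez Hertz, Absolute continuity of invariant measures for random diffeomorphisms, arXiv:2610.22654.

\bibitem[BRH17]{BRH17} A. Brown and F. Rodriguez Hertz, Measure rigidity for random dynamics on surfaces and related skew products, \emph{J. Amer. Math. Soc.} 30 (2017).

\bibitem[Chr72]{Chr72} J. P. R. Christensen, On sets of Haar measure zero in abelian Polish groups, \emph{Israel J. Math.} 13 (1972).

\bibitem[DD25]{DD25} J. DeWitt and D. Dolgopyat, Conservative coexpanding on average diffeomorphisms, arXiv:2503.06855.

\bibitem[DDZ26]{DDZ26} J. DeWitt, D. Dolgopyat and Z. Zhang, Ergodicity of (co)expanding on average random dynamical systems, arXiv:2605.21199.

\bibitem[HM06]{HM06} M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, \emph{Ann. of Math.} 164 (2006).

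\bibitem[HSY92]{HSY92} B. R. Hunt, T. Sauer and J. A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem[KH07]{KH07} V. Kaloshin and B. R. Hunt, Stretched exponential estimates on growth of the number of periodic points for prevalent diffeomorphisms I, \emph{Ann. of Math.} 165 (2007).

\bibitem[Mal17]{Mal17} D. Malicet, Random walks on $\mathrm{Homeo}(S^1)$, \emph{Comm. Math. Phys.} 356 (2017).

\bibitem[New79]{New79} S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, \emph{Publ. Math. IH\'ES} 50 (1979).

\bibitem[Pal00]{Pal00} J. Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000).

\bibitem[Sar02]{Sar02} O. Sarig, Subexponential decay of correlations, \emph{Invent. Math.} 150 (2002).

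\bibitem[Sta83]{Sta83} J. R. Stallings, Topology of finite graphs, \emph{Invent. Math.} 71 (1983).

\bibitem[Ste68]{Ste68} S. Steinberg, Meromorphic families of compact operators, \emph{Arch. Rational Mech. Anal.} 31 (1968).

\end{thebibliography}

\end{document}
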